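\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathrm E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\col}{\operatorname{col}}

\title{Confounder Adjustment in Multiple Hypothesis Testing\\ without Factor Strength Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
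\maketitle

\begin{abstract}
We consider testing $p$ outcomes, measured on $n$ samples, for sparse direct effects of a primary variable that is confounded by latent factors. Existing oracle guarantees require every factor to be strong enough to estimate. We show that factor strength can be dropped from the theory, and that what matters is the number $s$ of outcomes over which the factors are spread. A polynomial-time algorithm constructs surrogate variables without knowing the number of factors, their strength, or their correlation with the primary variable. With $k$ non-nulls and $k\log(ep/k)=o(s)$, the resulting $t$-tests attain the size and power of the oracle that observes the factors whenever $s\gg\sqrt{np}$. No test can do so uniformly otherwise, even if all other outcomes are known negative controls. For a bounded number of evenly spread factors the condition is just $p\gg n$, and $n$ may be fixed. We also prove a finite-sample bound on the false discovery rate. When $s$ is larger by a factor $\log p$, this bound tends to the nominal level and the procedure has the power of the oracle Benjamini--Hochberg procedure. An extension controls the false discovery proportion under correlated noise.
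\end{abstract}

\section{Introduction}

In a large-scale study, unrecorded variables such as batch or cell composition often affect thousands of outcomes and also correlate with the variable of interest. The usual remedy is to estimate them by factor analysis and adjust for the estimates \cite{leek,ruv,leapp}. Wang, Zhao, Hastie and Owen \cite{wang} placed these methods in one framework. They proved that the adjusted estimates can be as efficient as those of an oracle that observes the confounders.

That guarantee assumes a known number of strong factors. The data cannot confirm this assumption, because a factor that violates it may be undetectable. In this paper we determine when oracle inference is possible with no assumption on strength.

\medskip
\textit{The weak factor problem.}\quad
The three datasets analyzed in \cite{wang} have between 31 and 143 samples and between 12{,}600 and 54{,}675 outcomes. With the number of factors chosen by cross-validation, the adjusted statistics have standard deviations $1.33$, $1.68$ and $1.51$. The authors point to weak factors and small samples as causes of overdispersion, and neither is covered by their theory. They also leave open control of the false discovery rate (FDR), and inference when the noise is correlated across outcomes.

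\medskip
\textit{Previous methods.}\quad
The closest work is by McKennan and Nicolae \cite{mn19,mn22}. They correct a bias caused by moderately weak factors and recover the oracle limit distribution. Their weakest factor must still lie far above the detection threshold, and the non-null fraction they allow shrinks with its strength. Table~\ref{tab} compares the conditions. Extensions to many primary variables \cite{bing} and to generalized linear models \cite{du} also assume estimable factors. Harada \cite{harada} proves asymptotic FDR control with known loadings and well-separated signals. Section~\ref{sec:disc} discusses related work in econometrics.

\medskip
\textit{Statistical model of confounding.}\quad
We use the model of \cite{wang},
\begin{equation}\label{model}
Y=X\beta^T+Z\Gamma^T+E,
\end{equation}
where $Y$ is $n\times p$, $X$ is the primary variable, $Z$ is an unobserved $n\times r$ matrix and $\beta$ is sparse. Our starting point is that a factor need not be estimated in order to be harmless. A factor escapes detection in $YY^T$ only if its squared Frobenius norm is $O(\sqrt{np})$, the scale of the spectral transition in \cite{bbp}. If such a factor is spread over $s$ outcomes, it shifts each standardized statistic by $O\{(np)^{1/4}s^{-1/2}\}$. The difficulty is to use this fact when factors of all strengths are present together, with no eigengap, and are mixed with non-null effects of unknown size and location.

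\medskip
\textit{Contributions.}\quad
Our first contribution is an algorithm that replaces factor recovery by a weaker goal (Theorem~\ref{thm:main}). It returns at most $r$ surrogate variables. Adjusting for them inflates the variance no more than adjusting for $Z$, and leaves a confounding term with squared spectral norm of order at most $\sqrt{np}+k\log(ep/k)$. This holds for every $Z$ with $r\le n-2$, under a quantitative form of the identifiability condition on $\Gamma$.

Second, we derive finite-sample bounds on size, power and FDR (Theorems~\ref{thm:single} and~\ref{thm:fdr}). We know of no earlier finite-sample FDR guarantee for \eqref{model} with unknown loadings and no negative controls.

Third, we prove a matching lower bound (Theorem~\ref{thm:lower}). Oracle inference uniformly over factor strength is possible if and only if $s\gg\sqrt{np}$, provided $k\log(ep/k)=o(s)$. We also find the minimax rate of the loss relative to the oracle, and show that the FDR threshold is the same up to logarithmic factors.

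Finally, we extend the results to noise with any covariance of bounded spectral norm, given enough discoveries (Theorem~\ref{thm:corr}).

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
 & Wang et al.\ \cite{wang} & McKennan--Nicolae \cite{mn19} & This paper\\ \hline
Factor strength & $\ell\asymp n$ & $\ell\gtrsim1$, with eigengaps & arbitrary\\
Number of factors & known & known & unknown\\
Sample size & $n\to\infty$ & $n\to\infty$, $n<p$, $n^{3/2}=o(p\ell)$ & any $n=o(p)$\\
Non-null fraction & $o(n^{-1/2})$ & $o(\ell n^{-3/2})$ & $o(1)$\\ \hline
\end{tabular}
\caption{Sufficient conditions for oracle inference on one effect, for a bounded number of evenly spread factors and non-null effects of constant size. Here $\ell$ is the smallest nonzero squared singular value of $p^{-1/2}Z\Gamma^T$ after projecting out $X$. The detection threshold is $\ell\asymp\sqrt{n/p}$. The column for \cite{mn19} follows its arXiv version.}
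\label{tab}
\end{table}

\medskip
\textit{Outline.}\quad
Section~\ref{sec:model} gives the assumptions and Section~\ref{sec:inf} the method and main results. Section~\ref{sec:ext} contains extensions. Section~\ref{sec:disc} discusses earlier work and limitations. All proofs are in the Appendix.

\medskip
\textit{Notation.}\quad
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\Pi_\cU$ for the orthogonal projection on a subspace $\cU$, and $\col$ for column space. The $j$th column of $Y$ is $Y_j$. A set subscript keeps the indicated coordinates or columns and sets the others to zero. The standard normal distribution function is $\Phi$, and $\cN=\{j:\beta_j=0\}$.

\section{The Model}\label{sec:model}

\subsection{Linear model with confounders}

In \eqref{model} we treat $X\ne0$ and $Z$ as fixed, with $Z$ of full column rank $r\le n-2$. Random $(X,Z)$ independent of $E$ are covered by conditioning. No relation between $X$ and $Z$ is assumed. Put
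\[
L=Z\Gamma^T,\qquad x=X/\|X\|,\qquad b=\|X\|\beta,\qquad \cU_*=\col(Z)^\perp,\qquad \rho=\|\Pi_{\cU_*}x\|.
\]
Thus $\rho^{-2}$ is the variance inflation caused by adjusting for $Z$. In the Gaussian model of \cite{wang} it converges to $1+\|\boldsymbol\alpha\|^2$, where $\boldsymbol\alpha$ is their confounding parameter.

\begin{assumption}\label{a1}
The rows of $E$ are i.i.d.\ $\mathrm N(0,\Sigma)$. For a known $D\ge1$, $\|\Sigma\|\le D^2$ and $\sigma_j^2:=\Sigma_{jj}\ge D^{-2}$ for all $j$.
\end{assumption}

Let $\cU\subseteq\R^n$ be a subspace with $\Pi_\cU x\ne0$. Set $w=\Pi_\cU x/\|\Pi_\cU x\|$, $\cV=\cU\cap w^\perp$ and $\nu=\dim\cV$. Least squares regression of $Y_j$ on $X$ and a basis of $\cU^\perp$ gives
\begin{equation}\label{tstat}
\hat\beta_j=\frac{w^TY_j}{\|\Pi_\cU X\|},\qquad t_j=\frac{w^TY_j}{\|\Pi_\cV Y_j\|/\sqrt\nu}.
\end{equation}
The p-value $P_j$ refers $t_j$ to the $t_\nu$ distribution. It is two-sided unless stated otherwise, and $P_j=1$ if $\nu=0$. The \emph{oracle} uses $\cU=\cU_*$, and $F_j$ denotes the distribution function of its $j$th p-value. If $\rho=0$, we take the oracle p-values to be independent and uniform.

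\subsection{Sparsity and identifiability}

Fix an integer $1\le k\le p/2$ and a confidence parameter $u>0$, and define
\begin{equation}\label{lambda}
\lambda=D^2\bigl\{6\sqrt{p(n+u)}+9(n+u)+18k\log(ep/k)\bigr\}.
\end{equation}

\begin{assumption}\label{a2}
$b=b'+b''$, where $\|b'\|_0\le k$ and $\|b''\|^2\le\lambda$.
\end{assumption}

\begin{assumption}\label{a3}
$\|g_S\|^2\le\|g\|^2/17$ for all $g\in\col(\Gamma)$ and $|S|\le2k$.
\end{assumption}

The entries of $b'$ may be arbitrarily large. Assumption~\ref{a3} is a quantitative version of the identifiability condition in \cite{wang}, which excludes nonzero $2k$-sparse vectors from $\col(\Gamma)$.

The \emph{leverage} of outcome $j$ is $h_j=\max\{g_j^2:g\in\col(\Gamma),\|g\|\le1\}$. We say that the factors have \emph{spread} $s\in[1,p]$ if $h_j\le1/s$ for all $j$. One factor with $s$ equal nonzero loadings has spread $s$. Spread $s\ge34k$ implies Assumption~\ref{a3}.

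\begin{remark}
Spread and Assumption~\ref{a3} depend only on $\col(\Gamma)$. They are unchanged when any factor is rescaled by a nonzero constant, however small.
\end{remark}

\begin{remark}
The assumptions on $\Gamma$ and $\Sigma$ in \cite{wang} give $s\asymp p$. Their sparsity condition is $\|b\|_1=o(p)$. It implies Assumption~\ref{a2} for any $k\ge\|b\|_1$, by placing in $b'$ the entries larger than one in absolute value.
\end{remark}

\section{Statistical Inference}\label{sec:inf}

\subsection{Inference for the surrogate variables}

As in \cite{leapp}, let the columns of $Q$ be an orthonormal basis of $x^\perp$, and put $y=Y^Tx$ and $R=Q^TY$. Let $H_k$ keep the $k$ entries of a vector that are largest in absolute value. Ties below are broken by a fixed measurable rule.

\begin{description}
\item[Step 1] Let $\hat\tau$ be the smallest eigenvalue of $RR^T$, and let $G=RR^T-(\hat\tau-12\lambda)I$.
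\item[Step 2] Starting from $b^{(0)}=0$, iterate
\[
a^{(i)}=G^{-1}R(y-b^{(i)}),\qquad b^{(i+1)}=H_k(y-R^Ta^{(i)}).
\]
Put $\hat b=b^{(T)}$ with $T=\lceil\log_2(4+\|y\|/\sqrt\lambda)\rceil$, and $\hat Y=Y-x\hat b^T$.
\item[Step 3] Let $A=\hat Y\hat Y^T-(\hat\tau+600\lambda)I$. Let $\hat w$ maximize $w^Tx$ over unit vectors with $w^TAw\le0$. Let $\cM$ be the span of the eigenvectors of $A$ with nonpositive eigenvalues. Return $\hat\cU=\cM$ if $\hat w\in\cM$, and otherwise
\[
\hat\cU=\operatorname{span}(\hat w)+\{v\in\cM:v^TA\hat w=0\}.
\]
\end{description}

The surrogate variables are a basis of $\hat\cU^\perp$. Step 3 finds a largest subspace on which the corrected data look like noise, keeping as much of $X$ as possible.

The unit vector in $x^\perp$ that attains $\hat\tau$ is strictly feasible in Step 3, so $\hat w$ exists and $\hat w^Tx>0$. With $w\propto x-Qa$, the optimization minimizes $\|a\|^2$ under a single quadratic constraint. This is a generalized trust region problem \cite{more}, so the whole algorithm runs in polynomial time. Its only tuning inputs are $D$, $k$ and $u$.

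\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a1}--\ref{a3}, with probability at least $1-3e^{-u}$,
\begin{equation}\label{three}
\dim\hat\cU\ge n-r,\qquad \|\Pi_{\hat\cU}X\|\ge\|\Pi_{\cU_*}X\|,\qquad \|\Pi_{\hat\cU}Z\Gamma^T\|^2\le800\lambda.
\end{equation}
The lower bound on $\sigma_j$ is not needed, and $1/17$ may be replaced by $1/16$ in Assumption~\ref{a3}.
\end{theorem}

The first two inequalities say that the adjustment costs no more than the oracle's, in degrees of freedom or in variance. The third bounds the remaining confounding by a quantity that does not involve $Z$ or $\Gamma$.

\subsection{Hypothesis testing}

In this subsection $\Sigma$ is diagonal. To \emph{train} on a set of outcomes means to run the algorithm with all other columns of $Y$ set to zero.

\subsubsection{Test of a primary effect}

\begin{theorem}\label{thm:single}
Let $\Sigma$ be diagonal and let Assumptions~\ref{a1}--\ref{a3} hold. Compute \eqref{tstat} with the subspace trained on all outcomes except $j$, and put $\delta_j=D\sqrt{850\lambda h_j}$. For every $\alpha\in(0,1)$,
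\begin{align*}
\Pr(P_j\le\alpha)&\le\Phi\{\Phi^{-1}(\alpha)+\delta_j\}+3e^{-u}&&\text{if }\beta_j=0,\\
\Pr(P_j\le\alpha)&\ge\Phi\{\Phi^{-1}(F_j(\alpha))-\delta_j\}-3e^{-u}&&\text{for every }\beta_j.
\end{align*}
The same bounds hold for one-sided p-values and $\beta_j\ge0$. Moreover, with probability at least $1-3e^{-u}$, the law of $\hat\beta_j$ given the other outcomes is normal, with variance at most the oracle's and bias at most $\delta_j$ standard deviations.
\end{theorem}

For $s\asymp p$, the size and power guarantees therefore approach the oracle's as soon as $n=o(p)$ and $k=o(p)$. The sample size need not grow.

\subsubsection{Control of the false discovery rate}

Place each outcome in a pilot set $\cA$ independently with probability $\vartheta\le1/2$, and let $\cB$ be the rest. Compute the p-values in each set with the subspace trained on the other set. Within each set, run the step-up procedure with critical values $qi/p$, $i=1,2,\dots$. Let $\hat\cR$ be the union of the two rejection sets. Let $\cR^*(q)$ be the rejection set of the Benjamini--Hochberg procedure \cite{bh} at level $q$ applied to all $p$ oracle p-values.

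\begin{theorem}\label{thm:fdr}
Let $\Sigma$ be diagonal, let Assumptions~\ref{a1} and~\ref{a2} hold, and let the factors have spread $s$ with $\vartheta s\ge64k$. For $q\in(0,1)$ define
\[
\delta=40D\sqrt{\frac{\lambda}{\vartheta s}},\quad
\kappa=e^{\delta\{1+\delta+\sqrt{2\log(p/q)}\}},\quad
\omega=1-\frac{1-\vartheta}{\kappa},\quad
\epsilon=6e^{-u}+2re^{-\vartheta s/8}.
\]
Then $\mathrm{FDR}(\hat\cR)\le\kappa q+\epsilon$, and for every $j$,
\[
\Pr(j\in\hat\cR)\ge(1-2\sqrt\omega)\,\Pr\bigl\{j\in\cR^*((1-\sqrt\omega)q)\bigr\}-\epsilon.
\]
In particular, suppose that $p\to\infty$ with $D$ and $q$ fixed, and that
\begin{equation}\label{fdrcond}
\{\sqrt{np}+k\log(ep/k)\}\log p=o(s).
\end{equation}
If $u\to\infty$ and $\vartheta\to0$ slowly enough, then $\kappa\to1$, $\omega\to0$ and $\epsilon\to0$.
\end{theorem}

There is no lower bound on the number or size of the signals, so the global null is covered. Since $\kappa$ and an upper bound on $\epsilon$ are computable from $s$, exact control at a target level follows by lowering $q$, provided $\epsilon$ is below that level. Comparison with the oracle at a slightly smaller level is the criterion of Roquain and Verzelen \cite{rv}.

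\subsection{Limits of confounder adjustment}

Let $\Theta_0(s)$ be the set of parameters with $\Sigma=I$, $r=1$, $\rho^2=1/2$, spread $s$, and $\beta_j=0$ for all $j\ge2$. In this class the noise variances and the number of factors are known, and every outcome but the first is a negative control.

\begin{theorem}\label{thm:lower}
Let $n\ge3$, $1\le s\le p-1$ and $\gamma>0$. For every test $\phi$ there are $\theta_0,\theta_1\in\Theta_0(s)$, with $b_1=0$ and $b_1=\gamma$ respectively, such that
\[
\E_{\theta_1}\phi-\E_{\theta_0}\phi\le\frac{s\gamma^3}{\sqrt{(n-1)(p-1)}}+\frac{\gamma^2}{\sqrt{8(n-1)}}.
\]
\end{theorem}

To state the consequences, fix $D$ and a level $\alpha\in(0,1/2)$. Consider all parameters with $r\le n-2$, spread $s$ and $\|\beta\|_0\le k$ that satisfy Assumption~\ref{a1} with diagonal $\Sigma$. With $F_1$ referring to the one-sided oracle test, the minimax regret over this class is
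\[
\mathrm{Reg}=\inf_\phi\max\Bigl\{\sup_{\beta_1=0}(\E\phi-\alpha),\ \sup_{\beta_1>0}(F_1(\alpha)-\E\phi)\Bigr\}.
\]

\begin{corollary}\label{cor}
Let $n\ge3$ and $1\le s\le p-1$. Limits are taken as $p\to\infty$.
\begin{enumerate}
\item[(a)] If $k\log(ep/k)=o(s)$, then $\mathrm{Reg}\to0$ if and only if $\sqrt{np}=o(s)$.
\item[(b)] If $k\log(ep/k)\le\sqrt{np}$ and $n\ge\log p$, then, with constants depending only on $\alpha$ and $D$,
\[
\mathrm{Reg}\asymp\min\{1,(np)^{1/4}s^{-1/2}\}.
\]
\item[(c)] Suppose $s\log^{3/2}p=o(\sqrt{np})$ and $\log^2p=o(n)$. Let a procedure have FDR at most a fixed $q$ on $\Theta_0(s)$. Then at some parameter in $\Theta_0(s)$ it rejects the non-null hypothesis with probability at most $q+o(1)$, while $\cR^*(q)$ contains that hypothesis with probability $1-o(1)$.
\end{enumerate}
\end{corollary}

So the condition $s\gg\sqrt{np}$ is a property of the problem, and negative controls do not relax it.

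\section{Extensions}\label{sec:ext}

\subsection{Multiple regression}

Suppose the model contains further observed covariates of rank $d_0$, and $X$ is not in their span. They may be nuisance variables or other primary variables, and their coefficients are unrestricted. Multiply $Y$, $X$ and $Z$ by the transpose of an orthonormal basis of their orthogonal complement. This gives \eqref{model} with $n-d_0$ samples and the same oracle statistics. The row space of $L$ can only shrink, so all guarantees apply when $r\le n-d_0-2$.

\subsection{Correlated noise}

Theorem~\ref{thm:main} allows any $\Sigma$ of bounded norm. Holding out outcomes no longer gives independence, but a uniform law over subspaces can take its place. Train on all outcomes with $u=n$, and let $\hat\cR$ be the ordinary Benjamini--Hochberg rejection set at level $q$.

\begin{theorem}\label{thm:corr}
Let $p\to\infty$ with $D$, $q$ and $\eta\in(0,1)$ fixed. Suppose Assumption~\ref{a1} holds with arbitrary $\Sigma$, $\|\beta\|_0\le k$, $\rho>0$, $n-r-1\ge\log p$, and the spread satisfies \eqref{fdrcond}. Let $n(r+1)\log^2p=o(M)$. With probability tending to one, both of the following hold.
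\begin{enumerate}
\item[(a)] If $|\hat\cR|\ge M$, then $|\hat\cR\cap\cN|\le(1+\eta)q|\hat\cR|$.
\item[(b)] If $\cR^*=\cR^*((1-\eta)q)$ has $|\cR^*|\ge M$, then $|\hat\cR\setminus\cN|\ge|\cR^*\setminus\cN|-\eta|\cR^*|$.
\end{enumerate}
\end{theorem}

\subsection{Many factors}

Leverages sum to the rank of $\Gamma$, so $s\gg\sqrt{np}$ limits that rank to $o(\sqrt{p/n})$. The overall type I error can be controlled without this limit.

\begin{proposition}\label{prop}
Let $\Sigma$ be diagonal, let Assumptions~\ref{a1}--\ref{a3} hold with $1/64$ in place of $1/17$, and let the factors have spread $s$. Use the p-values of Theorem~\ref{thm:fdr} with $\vartheta=1/2$. For every $r\le n-2$ and $\alpha\in(0,1)$,
\[
\frac1p\sum_{j\in\cN}\{\Pr(P_j\le\alpha)-\alpha\}\le32D\sqrt{\lambda/p}+6e^{-u}+2re^{-s/16}.
\]
\end{proposition}

\section{Discussion}\label{sec:disc}

\subsection{Comparison with existing methods}

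Step 2 is the outlier iteration of She and Owen \cite{she} used in LEAPP \cite{leapp}. We apply it with all residual directions as regressors, in place of estimated loadings. Its analysis follows the hard thresholding argument in \cite{bhatia}. Subtracting the noise level from a Gram matrix is the classical errors-in-variables correction, and \cite{mn19} uses it for confounder adjustment. The optimization in Step 3 resembles the minimum variance beamformer \cite{capon} and the conic estimators of \cite{brt}. Learning from held-out hypotheses is used in \cite{ihw}.

Robustness to weak factors has been studied for other targets. Hirshberg \cite{hirshberg} shows that regularized least squares can give valid synthetic control inference without excluding them. Zhu \cite{zhu} and Armstrong, Weidner and Zeleneev \cite{awz} study matrix entries and a common panel coefficient. Liao et al.\ \cite{liao} allow the number of factors to be overestimated, provided that each factor's strength diverges. McKennan \cite{mck} estimates factors over a wide range of strengths. These results do not give uniform oracle tests for a sparse vector of confounded effects, or the threshold $s\asymp\sqrt{np}$.

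\subsection{Limitations}

When a lower bound on strength is assumed, earlier results cover cases that ours do not. Examples are $n\ge p$ in \cite{wang} and some localized factors in \cite{mn19}. Theorem~\ref{thm:lower} shows that these cases cannot be covered uniformly over strength.

Our sparsity condition is a logarithmic factor stronger than identifiability requires. The upper and lower FDR thresholds also differ by logarithmic factors. The proofs use Gaussian noise that is independent across samples. The numerical constants were chosen to keep the proofs short and are too conservative for datasets of ordinary size. Practical use would require calibrating them, and we report no numerical experiments.

\appendix
\section{Proofs}

\subsection{Noise bounds}

Let $\tau=\operatorname{tr}\Sigma$. For $|S|\le2k$, let $\cG_S\subseteq\R^p$ be spanned by $\col(\Gamma)$, $b''$ and the coordinate vectors indexed by $S$.

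\begin{lemma}\label{lem:noise}
With probability at least $1-3e^{-u}$,
\begin{equation}\label{event}
\|EE^T-\tau I\|\le\lambda,\qquad \max_{|S|\le2k}\|E\Pi_{\cG_S}\|^2\le\lambda.
\end{equation}
On this event, for every unit $v\in\R^n$, every $|S|\le2k$ and every $m\in\cG_S$,
\begin{equation}\label{key}
\tfrac12\|m\|^2-3\lambda\le(\|m\|-\sqrt\lambda)^2-2\lambda\le\|m+E^Tv\|^2-\tau\le(\|m\|+\sqrt\lambda)^2.
\end{equation}
\end{lemma}

\begin{proof}
For a fixed unit $v$, $E^Tv\sim\mathrm N(0,\Sigma)$. By \cite[Lemma 1]{lm}, $|\|E^Tv\|^2-\tau|\le2D^2(\sqrt{pz}+z)$ with probability at least $1-2e^{-z}$. Take $z=u+n\log9\le2.2(n+u)$ and a union bound over a $1/4$-net of the sphere with at most $9^n$ points. The norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on the net. This gives the first bound, with failure probability $2e^{-u}$.

Write $E=W\Sigma^{1/2}$ with $W$ standard Gaussian. For fixed $B$, $\E\|WB\|\le\sqrt n\|B\|+\|B\|_F$ \cite[Proposition 10.1]{hmt}, and $W\mapsto\|WB\|$ is $\|B\|$-Lipschitz. Since $\dim\cG_S\le n+2k$, Gaussian concentration gives
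\[
\|E\Pi_{\cG_S}\|\le D(\sqrt n+\sqrt{n+2k}+\sqrt{2z})
\]
with probability at least $1-e^{-z}$. Take $z=u+2k\log(ep/k)$ and a union bound over $|S|=2k$. The square of the right side is at most $D^2\{6(n+u)+18k\log(ep/k)\}\le\lambda$.

For \eqref{key}, expand the square and use $|m^TE^Tv|\le\sqrt\lambda\|m\|$ and $|\|E^Tv\|^2-\tau|\le\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We work on the event \eqref{event} and use Assumption~\ref{a3} with the constant $1/16$. Note that $L^Tv\in\col(\Gamma)$ for all $v$.

\medskip
\textit{The matrix $G$.}\quad
For $v\perp x$ we have $Y^Tv=L^Tv+E^Tv$. Since $r\le n-2$, some unit $v\perp x$ has $L^Tv=0$. Hence \eqref{key} gives
\begin{equation}\label{tau}
\tau-2\lambda\le\hat\tau\le\tau+\lambda.
\end{equation}
For $a\in\R^{n-1}$ and $v=Qa$, \eqref{key} and \eqref{tau} imply
\begin{equation}\label{G}
a^TGa\ge\tfrac12\|L^Tv\|^2+8\lambda\|v\|^2.
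\end{equation}
For $|S|\le2k$,
\[
\|R_S^Ta\|^2\le2\|(L^Tv)_S\|^2+2\|E_S^Tv\|^2\le\tfrac18\|L^Tv\|^2+2\lambda\|v\|^2\le\tfrac14a^TGa.
\]
Therefore
\begin{equation}\label{contract}
\|G^{-1/2}R_S\|\le\tfrac12\qquad(|S|\le2k).
\end{equation}

\medskip
\textit{The error of $\hat b$.}\quad
Suppose $\rho>0$. Let $w_*=\Pi_{\cU_*}x/\rho$, a unit vector with $w_*^Tx=\rho$ and $L^Tw_*=0$. Write $w_*/\rho=x-Qa_*$, so that $\|a_*\|\le1/\rho$ and
\[
y=R^Ta_*+b+\varepsilon,\qquad \varepsilon=E^Tw_*/\rho.
\]
Substituting in Step 2,
\[
G(a^{(i)}-a_*)=R(b'-b^{(i)})+\zeta,\qquad \zeta=R(b''+\varepsilon)+(\hat\tau-12\lambda)a_*.
\]
For $v=Qa$ we have $v^Tw_*/\rho=-a^Ta_*$, and so
\[
a^T\zeta=v^TL(b''+\varepsilon)+v^TEb''+\rho^{-1}v^T(EE^T-\tau I)w_*+(\hat\tau-\tau-12\lambda)a^Ta_*.
\]
By \eqref{event}, \eqref{tau} and $\rho\le1$, the four terms are bounded in absolute value by $\rho^{-1}$ times $2\sqrt\lambda\|L^Tv\|$, $\lambda\|v\|$, $\lambda\|v\|$ and $14\lambda\|v\|$. The Cauchy--Schwarz inequality and \eqref{G} give $|a^T\zeta|\le\rho^{-1}\sqrt{40\lambda}\sqrt{a^TGa}$. With $d_i=\|b^{(i)}-b'\|$, \eqref{contract} then yields
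\[
\|G^{1/2}(a^{(i)}-a_*)\|\le\tfrac12d_i+6.4\sqrt\lambda/\rho.
\]
Let $z=y-R^Ta^{(i)}$, so that $z-b'=b''+\varepsilon-R^T(a^{(i)}-a_*)$. Let $S$ be the union of the supports of $b'$ and $b^{(i+1)}$. As $b^{(i+1)}$ is a best $k$-sparse approximation of $z$, we have $\|(b^{(i+1)}-z)_S\|\le\|(b'-z)_S\|$. Using \eqref{contract} again,
\[
d_{i+1}\le2\|(z-b')_S\|\le2\bigl\{\sqrt\lambda+\sqrt\lambda/\rho+\tfrac14d_i+3.2\sqrt\lambda/\rho\bigr\}\le\tfrac12d_i+10.4\sqrt\lambda/\rho.
\]
Thus $d_T\le2^{-T}\|b'\|+20.8\sqrt\lambda/\rho$.

To bound $\|b'\|$, put $g=L^Tx$. Assumption~\ref{a3} gives $|g^Tb'|\le\|g\|\|b'\|/4$, so $\|b'+g\|^2\ge\frac{15}{16}\|b'\|^2$. Applying \eqref{key} with $v=x$ and $m=b+g$ gives $\|b+g\|\le\|y\|+3\sqrt\lambda$. Hence $\|b'\|\le1.04(\|y\|+4\sqrt\lambda)$, and $2^{-T}\|b'\|\le1.04\sqrt\lambda$. We conclude that
\begin{equation}\label{berr}
\rho\|\hat b-b\|\le23\sqrt\lambda.
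\end{equation}
This inequality is trivial when $\rho=0$.

\medskip
\textit{The first two claims.}\quad
Let $S$ now be the union of the supports of $b'$ and $\hat b$. For a unit vector $v$,
\[
\hat Y^Tv=m_v+E^Tv,\qquad m_v=L^Tv+(v^Tx)(b-\hat b)\in\cG_S.
\]
If $v\in\cU_*$, then $L^Tv=0$ and $|v^Tx|\le\rho$, so $\|m_v\|\le23\sqrt\lambda$. By \eqref{key} and \eqref{tau}, $\|\hat Y^Tv\|^2\le\hat\tau+578\lambda$. Thus $A$ is negative definite on $\cU_*$, and the Courant--Fischer theorem gives $\dim\cM\ge n-r$.

By construction $\dim\hat\cU\ge\dim\cM$. Indeed, when $\hat w\notin\cM$, we impose one linear constraint on $\cM$ and add a vector outside $\cM$. If $\rho>0$, then $w_*$ is feasible in Step 3, so $\|\Pi_{\hat\cU}x\|\ge\hat w^Tx\ge\rho$. If $\rho=0$ the second claim is trivial.

\medskip
\textit{The third claim.}\quad
The form $v^TAv$ is nonpositive on $\hat\cU$. This is clear when $\hat\cU=\cM$. Otherwise the form is nonpositive on both summands of $\hat\cU$, and the cross term vanishes. For a unit $v\in\hat\cU$, \eqref{key} and \eqref{tau} therefore give $(\|m_v\|-\sqrt\lambda)^2\le603\lambda$, so $\|m_v\|\le25.6\sqrt\lambda$. Outside $S$, the vector $m_v$ equals $L^Tv+(v^Tx)b''$. By Assumption~\ref{a3},
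\[
\tfrac{15}{16}\|L^Tv\|^2\le\|(L^Tv)_{S^c}\|^2\le26.6^2\lambda,
\]
so $\|L^Tv\|^2\le800\lambda$.\qed

\subsection{Testing in a fixed subspace}

We use three standard facts.

First, consider two normal laws with covariance $\sigma^2I$ whose means are at most $\delta\sigma$ apart. By the Neyman--Pearson lemma, their probabilities of any event differ by at most $\delta$ on the $\Phi^{-1}$ scale.

Second, $(\log\Phi)'(z)\le1+\max(-z,0)$ and $-\Phi^{-1}(t)\le\sqrt{2\log(1/t)}$. Hence, for $t\ge t_0$ and $K=\exp[\delta\{1+\delta+\sqrt{2\log(1/t_0)}\}]$,
\begin{equation}\label{ratio}
t/K\le\Phi\{\Phi^{-1}(t)-\delta\}\le\Phi\{\Phi^{-1}(t)+\delta\}\le Kt.
\end{equation}

Third, the power of a $t$-test is nondecreasing in the size of the noncentrality parameter, taken positive for the one-sided test. It is also nondecreasing in the degrees of freedom. The latter holds because the $t$-test is uniformly most powerful unbiased \cite{lr}, and a test that ignores some residual coordinates is unbiased.

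\begin{lemma}\label{lem:fixed}
Let $\cU$ be a fixed subspace with $\dim\cU\ge n-r$, $\Pi_\cU x\ne0$, $\|\Pi_\cU x\|\ge\rho$ and $\|\Pi_\cU L_j\|\le\delta\sigma_j$. For $t\in(0,1)$,
\[
\Pr(P_j\le t)\ge\Phi\{\Phi^{-1}(F_j(t))-\delta\}.
\]
If $\beta_j=0$, then also $\Pr(P_j\le t)\le\Phi\{\Phi^{-1}(t)+\delta\}$. The same holds for one-sided p-values when $\beta_j\ge0$.
\end{lemma}

\begin{proof}
The p-value depends only on $\Pi_\cU Y_j$. If $L_j$ were zero, $t_j$ would be noncentral $t$ with $\dim\cU-1$ degrees of freedom and noncentrality $b_j\|\Pi_\cU x\|/\sigma_j$. Its p-value would be uniform under the null, and by the third fact its distribution function would be at least $F_j$. Restoring $L_j$ shifts the mean of $\Pi_\cU Y_j$ by at most $\delta\sigma_j$. Now apply the first fact.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:single}}

Setting columns of $Y$ to zero sets the corresponding entries of $b$, rows of $\Gamma$, and rows and columns of $\Sigma$ to zero. This preserves Assumption~\ref{a2} and the bound on $\|\Sigma\|$.

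For $g\in\col(\Gamma)$, Assumption~\ref{a3} gives $\|g\|^2\le\frac{17}{16}\|g_{-j}\|^2$, where $g_{-j}$ has its $j$th entry set to zero. So the training data satisfy Assumption~\ref{a3} with $1/16$, and Theorem~\ref{thm:main} applies. On its event, for a unit $v\in\hat\cU$ and $g=L^Tv$,
\[
(v^TL_j)^2\le h_j\|g\|^2\le\tfrac{17}{16}h_j\cdot800\lambda\le\delta_j^2\sigma_j^2.
\]
The training data are independent of $Y_j$, so Lemma~\ref{lem:fixed} applies conditionally on them. The last statement follows from $\hat\beta_j-\beta_j=(w^TL_j+w^TE_j)/\|\Pi_{\hat\cU}X\|$.\qed

\subsection{Proof of Theorem~\ref{thm:fdr}}

Let $o_1,\dots,o_p$ be the rows of an orthonormal basis matrix of $\col(\Gamma)$. Then $\sum_jo_jo_j^T=I$ and $\|o_j\|^2=h_j\le1/s$. By the matrix Chernoff bound \cite[Theorem 1.1]{tropp}, the smallest eigenvalue of $\sum_{j\in\cA}o_jo_j^T$ is below $\vartheta/2$ with probability at most $re^{-\vartheta s/8}$. Outside this event,
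\begin{equation}\label{chernoff}
\|g_\cA\|^2\ge\tfrac12\vartheta\|g\|^2\qquad\text{for all }g\in\col(\Gamma).
\end{equation}
Then $\|g_S\|^2\le(2k/s)\|g\|^2\le\|g_\cA\|^2/16$ for $|S|\le2k$, so Theorem~\ref{thm:main} applies to $Y_\cA$.

Let $\Omega$ be the event that \eqref{chernoff} holds and that \eqref{three} holds for $Y_\cA$. It is determined by $(\cA,Y_\cA)$ and has probability at least $1-\epsilon/2$. On $\Omega$,
\[
\|\Pi_{\hat\cU}L_j\|^2\le\frac{1600\lambda}{\vartheta s}\le\delta^2\sigma_j^2\qquad\text{for all }j.
\]
Given $(\cA,Y_\cA)$, the p-values in $\cB$ are independent. Since $F_j(t)\ge t$, Lemma~\ref{lem:fixed} and \eqref{ratio} show that on $\Omega$, for $j\in\cB$ and $t\in[q/p,1)$,
\begin{equation}\label{cond}
\Pr(P_j\le t\mid\cA,Y_\cA)\ge F_j(t)/\kappa,\qquad \Pr(P_j\le t\mid\cA,Y_\cA)\le\kappa t\quad\text{if }j\in\cN.
\end{equation}
The same holds with $\cA$ and $\cB$ exchanged, because $1-\vartheta\ge\vartheta$.

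\medskip
\textit{False discovery rate.}\quad
Let $N_j\ge1$ be the number of rejections in $\cB$ when $P_j$ is replaced by zero. It is conditionally independent of $P_j$. The false discovery proportion in $\cB$ equals
\[
\sum_{j\in\cN\cap\cB}\frac{\mathbf 1\{P_j\le qN_j/p\}}{N_j}.
\]
By \eqref{cond}, its conditional mean on $\Omega$ is at most $\kappa q|\cB|/p$. The false discovery proportion of the union is at most the sum of the two proportions. Adding the two bounds gives $\kappa q+\epsilon$.

\medskip
\textit{Power.}\quad
Take an independent copy of the oracle p-values. Replace those in $\cA$ by $\infty$, and replace each of the others by $\infty$ independently with probability $1-1/\kappa$. Let $\cR'$ be the step-up rejection set for this vector, with critical values $qi/p$. A step-up set is monotone in the p-values and depends on them only through their maxima with $q/p$. Conditional independence and \eqref{cond} therefore give
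\[
\Pr(j\in\hat\cR)\ge\Pr(\Omega\cap\{j\in\cR'\})\ge\Pr(j\in\cR')-\epsilon.
\]
Unconditionally, each oracle p-value is deleted independently with probability $\omega$. Condition on the oracle copy, and suppose $j\in\cR^*=\cR^*((1-\sqrt\omega)q)$. By Markov's inequality, with probability at least $1-\omega-\sqrt\omega$, the index $j$ survives and so do at least $(1-\sqrt\omega)|\cR^*|$ members of $\cR^*$. The p-value of each such survivor is then at most $q/p$ times their number, so they all belong to $\cR'$. This proves the power bound.

Under \eqref{fdrcond}, $n=o(p)$, and $u\to\infty$ and $\vartheta\to0$ can be chosen so that $\lambda\log p=o(\vartheta s)$. Then $\kappa\to1$ and $\omega\to0$. Since $\lambda\ge n>r$, also $\epsilon\to0$.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Put $m=n-1$ and $\gamma_0^2=s\gamma^2/(p-1)$. We construct two priors on $\Theta_0(s)$. Under both, $v$ is uniform on $\{\pm m^{-1/2}\}^m$, $Z=x+Qv$, and $\Gamma_2,\dots,\Gamma_p$ are independent and uniform on $\{\pm\gamma_0\}$. Under the null prior, $(b_1,\Gamma_1)=(0,\gamma)$. Under the alternative prior, $(b_1,\Gamma_1)=(\gamma,0)$. In both cases $\rho^2=1/2$ and all leverages are at most $1/s$.

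Let $\mathbb P_0$ and $\mathbb P_1$ be the two marginal laws of $Y$. The pair $(v,Y_{-1})$, where $Y_{-1}$ omits the first outcome, has the same law under both priors. Under both, $x^TY_1$ is $\mathrm N(\gamma,1)$ and independent of $(v,Y_{-1},Q^TY_1)$. Let $W_t=\sqrt t\,v+N$, with $N$ an independent standard normal vector. Then $Q^TY_1$ is distributed as $W_{\gamma^2}$ under the null and as $W_0$ under the alternative. Writing $I$ for mutual information,
\[
\mathrm{KL}(\mathbb P_0\|\mathbb P_1)=\frac{\gamma^2}2-I(v;W_{\gamma^2}\mid Y_{-1})=\frac12\int_0^{\gamma^2}\E\bigl\|\E(v\mid Y_{-1},W_t)\bigr\|^2dt.
\]
The second equality uses $\|v\|=1$ and the identity of \cite{gsv}: the derivative in $t$ of the mutual information is half the minimum mean squared error.

For a uniform sign with posterior mean $\mu$, Pinsker's inequality shows that the mutual information is at least $\E\mu^2/2$. The coordinates of $v$ are independent, so their mutual informations sum to at most that of $v$. Hence the integrand is at most
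\[
\frac2mI(v;Y_{-1},W_t)\le\frac2m\Bigl\{I(v;Y_{-1})+\frac t2\Bigr\}.
\]
Given $v$, the columns $Y_j$, $j\ge2$, are independent equal mixtures of $\mathrm N(\pm\gamma_0Z,I)$, with $\|Z\|^2=2$. Each mixture has $\chi^2$ divergence $\cosh(2\gamma_0^2)-1$ from $\mathrm N(0,I)$. Therefore
\[
I(v;Y_{-1})\le(p-1)\log\cosh(2\gamma_0^2)\le\frac{2s^2\gamma^4}{p-1},
\]
and
\[
\mathrm{KL}(\mathbb P_0\|\mathbb P_1)\le\frac{2s^2\gamma^6}{m(p-1)}+\frac{\gamma^4}{4m}.
\]
By Pinsker's inequality, the prior means of $\E\phi$ differ by at most the stated bound. Choose $\theta_0$ to maximize $\E\phi$ over the null support and $\theta_1$ to minimize it over the alternative support.\qed

\subsection{Proof of Corollary~\ref{cor}}

Let $\Delta=\min\{1,(np)^{1/4}s^{-1/2}\}$ and $\gamma=c\Delta$, with $c\le1$. The bound in Theorem~\ref{thm:lower} is at most $(2c^2+c/4)\gamma$. At $\theta_1$ the oracle has noncentrality $\gamma/\sqrt2$ and at least one degree of freedom. With one degree of freedom, the one-sided power has a positive continuous derivative in the noncentrality. So the oracle power is at least $\alpha+c_\alpha\gamma$ for some $c_\alpha>0$. It follows that $2\,\mathrm{Reg}\ge(c_\alpha-2c^2-c/4)\gamma$. Taking $c$ small gives $\mathrm{Reg}\gtrsim\Delta$, which proves the lower bounds in (a) and (b).

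If $s\ge34k$, Theorem~\ref{thm:single} gives $\mathrm{Reg}\le D\sqrt{850\lambda/s}+3e^{-u}$. For (a), let $u\to\infty$ slowly. For (b), if $n>p$ or $s<34k$, then $\Delta$ is bounded below and there is nothing to prove. Otherwise take $u=\log p$. Then $\lambda\lesssim\sqrt{np}$ and $e^{-u}\le\Delta$.

For (c) we use the tail bound
\begin{equation}\label{ttail}
\Pr(|t_\nu|\ge c)\le(1+c^2/\nu)^{-\nu/2}.
\end{equation}
It holds because $\nu/(\nu+t_\nu^2)$ is $\mathrm{Beta}(\nu/2,1/2)$, which is stochastically larger than $\mathrm{Beta}(\nu/2,1)$. Take $\gamma^2=6\log p$, and let $\phi$ indicate rejection of the first hypothesis. The bound in Theorem~\ref{thm:lower} is $o(1)$. Since $\theta_0$ is a global null, $\E_{\theta_0}\phi\le q$. By \eqref{ttail}, the oracle's critical value at level $q/p$ is at most $\sqrt{(2+o(1))\log p}$. Its noncentrality at $\theta_1$ is $\sqrt{3\log p}$ and its degrees of freedom diverge, so it rejects with probability tending to one.\qed

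\subsection{Proof of Theorem~\ref{thm:corr}}

Below, $C$ depends only on $D$, $q$ and $\eta$. By \eqref{fdrcond}, Theorem~\ref{thm:main} applies for large $p$, and $n\le p$ and $k=o(p)$. Put $\delta=D\sqrt{800\lambda/s}$, so that $\delta\sqrt{\log p}\to0$. Choose $d>0$ with
\[
\delta=o(d),\qquad d\sqrt{\log p}\to0,\qquad d^{-2}n(r+1)\log p=o(M).
\]
Let $t$ range over the $2p$ thresholds $qi/p$ and $(1-\eta)qi/p$. For $\nu\ge n-r-1$, let $c$ be the two-sided $t_\nu$ critical value at level $t$. By \eqref{ttail}, $c^2/\nu\le C$.

\medskip
\textit{A uniform law.}\quad
Put $\xi_j=E_j/\sigma_j$. Fix an index set $J$, numbers $\mu_j\ge0$ and signs $\varsigma_j$. For a unit vector $w$ and a subspace $\cV\perp w$ of dimension $\nu$, define
\[
T_j=\mu_j+\varsigma_jw^T\xi_j-c\|\Pi_\cV\xi_j\|/\sqrt\nu,\qquad N(a)=\#\{j\in J:T_j\ge a\}.
\]
The mean of $N(a)$ depends on $(w,\cV)$ only through $\nu$. We claim that, with probability tending to one and uniformly in $w$, $\cV$, $t$ and $a\in\{-d,0,d\}$,
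\begin{equation}\label{ulln}
N(a)=(1+o(1))\,\E N(0)+o(M).
\end{equation}

Let $f$ rise linearly from $0$ at $a-d$ to $1$ at $a$, and be constant elsewhere. Put $\Psi=\{\sum_{j\in J}f(T_j)^2\}^{1/2}$. Then $N(a)\le\Psi^2$ and $\E\Psi^2\le\E N(a-d)$. If instead $f$ rises between $a$ and $a+d$, then $N(a)\ge\Psi^2$ and $\E\Psi^2\ge\E N(a+d)$.

Write $E=W\Sigma^{1/2}$. In either case $\Psi$ is $(C/d)$-Lipschitz in $W$ for the Frobenius norm. By Gaussian concentration and the Poincar\'e inequality,
\[
|\Psi-(\E\Psi^2)^{1/2}|\le C(1+\sqrt z)/d
\]
with probability at least $1-2e^{-z}$.

The pair $(w,\cV)$ is described by an orthonormal basis of $\cV^\perp$ with first vector $w$. This basis has at most $r+1$ vectors. For each $\nu$, such bases admit a net, of accuracy $p^{-3}$ in each vector, whose log-cardinality is at most $Cn(r+1)\log p$. Rounding to the net changes $\Psi$ by at most $Cp^{-2}(\sum_j\|\xi_j\|^2)^{1/2}/d$. By Markov's inequality this is at most $C/d$ with probability tending to one. A union bound over the net, $t$ and $\nu$ gives $|\Psi-(\E\Psi^2)^{1/2}|=o(\sqrt M)$ uniformly.

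Finally, $\Pr(T_j\ge0)\ge t/2\ge(1-\eta)q/(2p)$. Moving the cutoff by at most $2d$ is equivalent to shifting the mean of $\xi_j$ along $w$ by that amount. By \eqref{ratio}, this changes each probability by a factor $1+o(1)$. This proves \eqref{ulln}.

\medskip
\textit{Counting rejections.}\quad
On the event \eqref{three}, the term $L_j$ changes $\{\pm w^TY_j-c\|\Pi_\cV Y_j\|/\sqrt\nu\}/\sigma_j$ by at most $C\delta\le d$. Apply \eqref{ulln} with $J=\cN$, $\mu_j=0$ and each of the two constant signs. The number of null p-values at most $t$ is then
\[
(1+o(1))|\cN|t+o(M),
\]
both for our procedure and for the oracle. Taking $t=q|\hat\cR|/p$ proves (a).

For (b), take $J=\cN^c$, $\mu_j=\rho|b_j|/\sigma_j$ and $\varsigma_j=\operatorname{sign}(b_j)$. Let $B(t)$ be the value of $\E N(0)$ at $\nu=n-r-1$. Since $\|\Pi_{\hat\cU}x\|\ge\rho$ and power is nondecreasing in $\nu$, at least $(1-o(1))B(t)-o(M)$ of our non-null p-values are at most $t$.

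The oracle has at most $(1+o(1))B(t)+o(M)$ such p-values with a statistic of the correct sign. It has at most $kt+o(M)$ with the wrong sign, by \eqref{ulln} with $\mu_j=0$ and the signs reversed.

Now set $t=(1-\eta)q|\cR^*|/p$, for which $kt=o(|\cR^*|)$. At this threshold our non-null count is at least $|\cR^*\setminus\cN|-o(|\cR^*|)$. Our total count is at least $(1-o(1))|\cR^*|\ge pt/q$. The Benjamini--Hochberg procedure at level $q$ therefore rejects all our p-values that are at most $t$, which proves (b).\qed

\subsection{Proof of Proposition~\ref{prop}}

With $\vartheta=1/2$, \eqref{chernoff} reads $\|g\|^2\le4\|g_\cA\|^2$. The training data then satisfy Assumption~\ref{a3} with $1/16$. So, except with probability $3e^{-u}+re^{-s/16}$, the vector $w$ used to test $\cB$ satisfies $\|L^Tw\|^2\le3200\lambda$.

Condition on $(\cA,Y_\cA)$. For a null $j\in\cB$, the numerator and denominator of $t_j$ are independent, and $\Pi_\cV L_j$ makes the denominator stochastically larger. Hence the conditional size is at most $\alpha+D|w^TL_j|/\sqrt{2\pi}$. By the Cauchy--Schwarz inequality, the excesses over $\alpha$ in $\cB$ sum to at most $D\sqrt{3200\lambda|\cB|/(2\pi)}$. Add the corresponding bound for $\cA$ and use $\sqrt{|\cA|}+\sqrt{|\cB|}\le\sqrt{2p}$.\qed

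\end{document}
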